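\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\den}{den}

\title{An almost sharp inhomogeneous Duffin--Schaeffer Theorem for every shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inhomogeneous Duffin--Schaeffer Conjecture was recently disproved. We give a replacement that applies to every real shift and every approximation function: a series whose convergence implies measure zero, and whose divergence with an extra factor $(\log\log q)^{\eps}$ implies full measure. For irrational non-Liouville shifts it is the Duffin--Schaeffer series itself. For non-zero rational shifts it is an averaged form of Catlin's series, and we show that there the extra factor cannot be removed.
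\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $\psi:\N\to[0,\infty)$ and $\gamma\in\mathbb R$, and consider the intervals
\[
I(a,q):=\Bigl[\frac{a+\gamma-\psi(q)}{q},\frac{a+\gamma+\psi(q)}{q}\Bigr],\qquad (a,q)\in\Z\times\N .
\]
For non-increasing $\psi$, the work of Khintchine \cite{Kh}, Sz\"usz \cite{Sz} and Schmidt \cite{Sc} shows that almost every or almost no real number lies in infinitely many of them, according as $\sum_q\psi(q)$ diverges or converges. Without monotonicity this is false for every $\gamma$ \cite{DS,Ra}. In the hope of treating all $\psi$, one passes to
\[
W'(\psi,\gamma):=\{\alpha\in[0,1):\ \alpha\in I(a,q)\text{ for infinitely many }(a,q)\text{ with }\gcd(a,q)=1\}.
\]
Let $\lambda$ be Lebesgue measure and $\varphi$ Euler's function. Koukoulopoulos and Maynard \cite{KM} proved the conjecture of Duffin and Schaeffer that $\lambda(W'(\psi,0))$ is $1$ or $0$ according as
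\begin{equation}\label{DS}
\sum_{q\in\N}\frac{\psi(q)\varphi(q)}{q}
\end{equation}
diverges or converges. Ram\'irez \cite{Ra} proposed the same statement for all $\gamma$. Hauke-Treuer, Maynard and Pollington \cite{HMP}, and independently He and Liao \cite{HL}, refuted it for all non-zero rationals and for some Liouville numbers. This raises the question of what should replace \eqref{DS}, and, as asked in \cite{HMP}, whether the answer depends on the Diophantine nature of $\gamma$. We answer both questions up to a factor $(\log\log q)^\eps$.

To each $q$ with $\psi(q)>0$ we attach a rational \emph{model} $\gamma_q$ of the shift:
\[
\gamma_q:=\begin{cases}
\gamma&\text{if $\gamma$ is rational},\\
0&\text{if $\gamma$ is irrational and not Liouville},\\
\text{the last convergent of $\gamma$ with denominator $\le\max(1,\psi(q)^{-1/2})$}&\text{if $\gamma$ is Liouville}.
\end{cases}
\]
For such $q$ and $\gcd(a,q)=1$, the \emph{label} of $I(a,q)$ is the rational number $\xi(a,q):=(a+\gamma_q)/q$. Let $U_\xi$ be the union of all intervals with label $\xi$. We write $\den\xi$ for the reduced denominator of $\xi$, and $L(q):=\log\log(q+20)$.

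\begin{thm}\label{main}
Let $\gamma\in\mathbb R$ and $\psi:\N\to[0,\infty)$ be arbitrary. Then
\[
\lambda(W'(\psi,\gamma))=\begin{cases}
0&\text{if }\ \displaystyle\sum_{\xi\in\mathbb Q\cap[0,1)}\lambda(U_\xi)<\infty,\\[4mm]
1&\text{if }\ \displaystyle\sum_{\xi\in\mathbb Q\cap[0,1)}\frac{\lambda(U_\xi)}{L(\den\xi)^\eps}=\infty\ \text{ for some }\eps>0.
\end{cases}
\]
\end{thm}

If all models are $0$, each label belongs to a single interval. So Ram\'irez's conjecture holds up to the extra factor for all irrational shifts outside a set of Hausdorff dimension zero, including all algebraic irrationals.

\begin{thm}\label{nonL}
Let $\gamma$ be irrational and not Liouville. If $\sum_q\frac{\psi(q)\varphi(q)}{qL(q)^\eps}=\infty$ for some $\eps>0$, then $\lambda(W'(\psi,\gamma))=1$.
\end{thm}

For rational shifts the criterion can be put in a form that does not involve $\gamma$. Set
\[
N_t(n):=\#\Bigl\{q:\ n\mid q,\ \frac{\psi(q)}q>t\Bigr\},\qquad
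\Delta^*(n):=\int_0^\infty\min\Bigl(1,\frac{\varphi(n)}nN_t(n)\Bigr)\,dt .
\]
Up to a factor $2$, $\Delta^*(n)$ is the mean of the $\lceil n/\varphi(n)\rceil$ largest values of $\psi(q)/q$ over the multiples $q$ of $n$.

\begin{thm}\label{rat}
Let $\gamma\in\mathbb Q\setminus\{0\}$. Then
\[
\lambda(W'(\psi,\gamma))=\begin{cases}
0&\text{if }\ \sum_n\varphi(n)\Delta^*(n)<\infty,\\
1&\text{if }\ \sum_n\varphi(n)\Delta^*(n)L(n)^{-\eps}=\infty\ \text{ for some }\eps>0.
\end{cases}
\]
\end{thm}

The examples of \cite{HMP,HL} rest on many intervals having the same centre. Theorems \ref{main} and \ref{rat} correct for this, so one might expect them to hold with $\eps=0$. They do not.

\begin{thm}\label{sharp}
For every $\gamma\in\mathbb Q\setminus\{0\}$ there is $\psi:\N\to[0,1/2]$ such that $\sum_\xi\lambda(U_\xi)=\sum_n\varphi(n)\Delta^*(n)=\infty$ and $\lambda(W'(\psi,\gamma))=0$.
\end{thm}

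We add several comments.
\begin{enumerate}
\item With the largest value in place of the mean, $\sum_n\varphi(n)\Delta^*(n)$ becomes Catlin's series, which governs homogeneous approximation by not necessarily reduced fractions \cite{KM}.

\item The Diophantine type of $\gamma$ changes the answer by a power of $\log\log q$. Let $y_k=\exp(2^k)$ and $\Pi_k=\prod_{p\le y_k}p$, and put $\psi(q)=q(\log y_k)^\beta/\Pi_k$ if $q\mid\Pi_k$, $q\nmid\Pi_{k-1}$ for some $k\ge1$, and $\psi(q)=0$ otherwise. For $\beta=0$ this is essentially the function in \cite{HMP}. For irrational non-Liouville $\gamma$, the measure of $W'(\psi,\gamma)$ jumps from $0$ to $1$ at $\beta=0$. For rational $\gamma\ne0$ it jumps at
\[
\beta_0=1-\frac{1+\log\log2}{\log2}=0.086\ldots,
\]
the constant that arises from the optimization in \cite{HMP}. We check this at the end of Section \ref{proofs}.

\item Our results do not decide the measure when the series diverges but converges with every weight $L^{-\eps}$. By Theorem \ref{sharp}, an exact criterion would need a different series, already for $\gamma=1$.

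\item Sufficient conditions for $\lambda(W'(\psi,\gamma))=1$ were obtained by Yu \cite{Yu1} by Fourier methods. Most other positive results on the line drop or alter the condition $\gcd(a,q)=1$. This applies to \cite{Yu2,CT}, to the shift-reduced theorem of Beresnevich, Hauke and Velani \cite{BHV} for rational shifts, and to the recent proof \cite{OAI} that divergence of \eqref{DS} suffices for every $\gamma$ when all numerators are allowed. For extra divergence in the homogeneous problem, see \cite{HPV,ALMTZ,Ai}.

\item Replacing $\gamma$ by a rational approximation that depends on $q$ goes back to Schmidt \cite{Sc} and to Chow and Technau \cite{CT}. Lemma \ref{ratio} adapts the concentration argument of Green and Walker \cite{GW}, which grew out of \cite{KM}. The paper \cite{OAI} also combines that argument with rational models to treat close pairs. The passage from a second moment bound and equidistribution to full measure is as in \cite{BHV,OAI}. For $\gamma\neq0$, the only deep result that we quote is the bilinear estimate of Hauke-Treuer, Vazquez and Walker \cite{HVW}.
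\end{enumerate}

\section{Heuristic overview of the proof}

Consider denominators with $\log\log q\le R$ whose contribution to the series is about $R^\eps$. We want to show, by a second moment, that their intervals cover a positive proportion of the circle.

Write $g=\gcd(q,r)$, $q=gq'$ and $r=gr'$. The centres of $I(a,q)$ and $I(b,r)$ differ by
\[
\frac{H-\gamma(q'-r')}{[q,r]},\qquad H=ar'-bq'.
\]
So the intervals can meet only if $H$ lies in a window around $\gamma(q'-r')$, whose length $D$ is about $[q,r]$ times the larger radius. If $D$ is large, we average over $H$ and expect quasi-independence. If $D$ is tiny, the window usually contains no integer, but when it does the overlap is $1/D$ times larger than independence predicts. Known GCD estimates show that such pairs are borderline. We need to gain a small power of $D$ from the condition that $\gamma(q'-r')$ is within $D$ of an integer.

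This condition involves only the ratio $q'/r'$. Our main tool is a GCD estimate that gains a fixed power of $\delta$ whenever the ratios are confined to an \emph{arbitrary} set of density $\delta$. The ratios satisfying the condition do have small density, unless they are all explained by one very good rational approximation to $\gamma$. In that case the approximation is the model of both $q$ and $r$, and the two intervals have the same label. This is why labels are the right correction.

The same tool handles the coprimality conditions. Those for $a$ and $b$ reinforce each other when $H$ has many prime factors. In the homogeneous problem $|H|\ll D$, so $H$ has few prime factors, but here $H$ is huge. Once more, the bad event confines $q'/r'$ to a set of small density.

The tool loses a power of $R$, so we use it only where the saving is a larger power. The remaining short windows are treated by \cite{HVW}. Finally, among the denominators that compete for the labels with denominator $n$, we keep only about $n/\varphi(n)$. This suffices to hit most of those labels, and leaves few repetitions.

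\section{Proof of the Theorems}\label{proofs}

\subsection*{Notation}
The letter $p$ denotes a prime, $v_p$ the $p$-adic valuation, and $[q,r]$ the least common multiple. For a pair $(q,r)$ we always write $g=\gcd(q,r)$, $q'=q/g$, $r'=r/g$. Implied constants may depend on $\gamma$ and on the small parameters $\eps,\eta$, and $R$ is large in terms of these. We use freely that if $L(N)\le R+1$, then
\begin{equation}\label{rankin}
\sum_{v\mid N}v^{-1+1/R}\ll R,\qquad \frac N{\varphi(N)}\ll R,\qquad\sum_{p\mid N}\frac1p\ll\log R.
\end{equation}
These follow from Mertens' estimates on separating the primes $p\le e^R$ from the $O(e^R)$ other prime factors of $N$. Every model $\gamma_q=A/B$, written in lowest terms with $B\ge1$, satisfies
\begin{equation}\label{model}
B\ll1+\psi(q)^{-1/2},\qquad|B\gamma-A|\ll1.
\end{equation}
Denominators of convergents grow at least geometrically. Hence $O(\log Z)$ models have $B\le Z$, and only $O(1)$ models occur as $\psi(q)$ varies by a bounded factor.

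Put $\cQ_R:=\{q:\psi(q)>0,\ L(q)\le R\}$. For $\cQ\subseteq\cQ_R$ let
\[
\Sigma(\cQ):=\sum_{A/B}\ \sum_{\xi\in\mathbb Q\cap[0,1)}\lambda\Bigl(\bigcup_{\substack{q\in\cQ,\ \gamma_q=A/B\\ \gcd(a,q)=1,\ \xi(a,q)=\xi}}I(a,q)\Bigr).
\]
This is monotone and subadditive in $\cQ$, and $\Sigma(\{q\})=2\psi(q)\varphi(q)/q$. All our positive results come from the following statement.

\begin{prop}\label{key}
Let $\gamma\ne0$ and $\lambda(W'(\psi,\gamma))<1$. Then for every $\eps>0$ we have $\Sigma(\cQ_R)\le R^\eps$ for all sufficiently large $R$.
\end{prop}

\subsection*{Counting labels}
Fix a model $A/B$. For $\gcd(a,q)=1$ the number $d(a,q):=\gcd(aB+A,q)$ is coprime to $AB$; in particular it is $1$ if $A=0$. For $n,d\in\N$ with $\gcd(d,AB)=1$, put
\begin{align*}
\cY(n,d)&:=\{c\bmod nB:\ \gcd(c,n)=1,\ cd\equiv A\!\!\pmod B\},\\
\cX(n,d)&:=\{c\in\cY(n,d):\ \gcd((cd-A)/B,\,n)=1\}.
\end{align*}
Modulo $1$, the labels $\xi(a,nd)$ with $d(a,nd)=d$ are exactly the fractions $c/(nB)$ with $c\in\cX(n,d)$. These fractions are reduced, so a label determines $n$ and $d\bmod B$. The set $\cY(n,d)$ depends only on these data, and we set
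\[
Y(n):=|\cY(n,d)|=n\prod_{p\mid n,\ p\nmid B}\Bigl(1-\frac1p\Bigr),\qquad \sigma(n):=\prod_{p\mid n,\ p\nmid A}\Bigl(1-\frac1p\Bigr).
\]

\begin{lem}\label{labels}
\begin{enumerate}[(a)]
\item $\cX(n,d)$ is empty exactly when $2\mid n$ and $2\nmid ABd$. Otherwise
\[
Y(n)\sigma(n)\ll|\cX(n,d)|\le Y(n)\sigma(n)\,d/\varphi(d).
\]
\item If $d_1\ne d_2$ are congruent modulo $B$ and at most $2e^{R^2}$, then
\[
|\cX(n,d_1)\cap\cX(n,d_2)|\ll Y(n)\sigma(n)^2(\log R)^2.
\]
\item For $q\in\cQ_R$ we have $\sum_{d\mid q,\ d>e^{R^2}}q/d\ll qRe^{-R}$. This sum bounds the number of $a\bmod q$ with $d(a,q)>e^{R^2}$.
\item For $\cQ\subseteq\cQ_R$ we have $\sum_{q\in\cQ}\psi(q)\ll R^2\,\Sigma(\cQ)$.
\end{enumerate}
The implied constants are absolute.
\end{lem}

\begin{proof}
Choose $c\in\cY(n,d)$ uniformly. The events $cd\equiv A\pmod{pB}$, for $p\mid n$, are independent, and $\cX(n,d)$ is the event that none occurs. Such an event is impossible if $p\mid Ad$. Otherwise it has probability $1/p$ if $p\mid B$, and $1/(p-1)$ if $p\nmid B$. This gives (a).

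Let $k=d_1d_2|d_1-d_2|$. For $p\nmid Ak$ the events for $d_1$ and $d_2$ are disjoint, so both are avoided with probability at most $1-2/p\le(1-1/p)^2$. As $k/\varphi(k)\ll\log R$, we get (b). Part (c) follows from \eqref{rankin}.

For (d), each $q\in\cQ$ has a divisor $d\in\{1,2\}$ coprime to $AB$ with $\cX(q/d,d)\ne\emptyset$. This supplies $\gg q/R^2$ labels, and for a given model a label is supplied in this way by at most two $q$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{nonL} assuming Proposition \ref{key}]
Suppose that $\sum\lambda(U_\xi)<\infty$. Each $q$ has $\varphi(q)$ labels modulo $1$, so $\psi(q)/q\to0$. By the Borel--Cantelli Lemma, almost every $\alpha$ lies in only finitely many of the sets $U_\xi+\Z$. The intervals with label $\xi$ shrink to $\xi$ as $q\to\infty$, so an irrational $\alpha$ lies in only finitely many intervals with label in $\xi+\Z$. Hence $\lambda(W'(\psi,\gamma))=0$.

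For the second assertion we may assume $\gamma\ne0$, by \cite{KM}. Suppose that $\lambda(W'(\psi,\gamma))<1$. Proposition \ref{key} and Lemma \ref{labels}(d) give $\sum_{q\in\cQ_R}\psi(q)\ll R^3$ for large $R$. With the divisor bound this yields
\begin{equation}\label{smalln}
\sum_q\frac{\psi(q)}q\sum_{n\mid q,\ n<\sqrt q}n<\infty.
\end{equation}
So the intervals $I(a,q)$ whose label lies in $[0,1)$ and has denominator less than $\sqrt q$ have finite total length. The others satisfy $L(q)\le L(\den\xi(a,q))+1$. They contribute $\ll\sum_{j\ge0}2^{-j\eps}\Sigma(\cQ_{2^j+1})$ to the weighted series, and this is finite by Proposition \ref{key} with $\eps/2$. Thus the weighted series converges for every $\eps>0$. This proves Theorem \ref{main}, of which Theorem \ref{nonL} is a special case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rat} assuming Proposition \ref{key}]
Now $A/B=\gamma$ is fixed, so $Y(n)\asymp\varphi(n)$ and $\sigma(n)\asymp\varphi(n)/n$. Put $f(n)=\varphi(n)^2/n$. We have $\sum_\xi\lambda(U_\xi)=2\int_0^\infty X_t\,dt$, where $X_t$ is the number of labels in $[0,1)$ of the $q$ with $\psi(q)/q>t$.

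Call $n$ \emph{light} if $f(n)N_t(n)<\varphi(n)$. Multiples of light numbers are light. If $n$ is not light, we bound the number of labels with denominator $nB$ by $B\varphi(n)$. For light $n$ we use Lemma \ref{labels}(a), together with $d/\varphi(d)\le\sum_{k\mid d}1/\varphi(k)$ and $f(n)f(k)\le f(nk)$. They contribute
\[
\ll\sum_{k}\frac1{\varphi(k)f(k)}\sum_{n\text{ light}}f(nk)N_t(nk)\ll\sum_{n\text{ light}}f(n)N_t(n).
\]
Integrating over $t$ gives
\begin{equation}\label{compare}
\sum_\xi\lambda(U_\xi)\ll\sum_n\varphi(n)\Delta^*(n),
\end{equation}
and the first assertion follows from Theorem \ref{main}.

Let $\Delta_R^*$ be defined like $\Delta^*$, using only $q\in\cQ_R$. We claim that
\begin{equation}\label{reverse}
\sum_n\varphi(n)\Delta_R^*(n)\ll(\log R)^2\,\Sigma(\cQ_R).
\end{equation}
Given this, the second assertion follows from \eqref{smalln} and Proposition \ref{key} as in the previous proof.

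By Lemma \ref{labels}(c) and (d), we may ignore the multiples $q=nd$ with $d>e^{R^2}$. Fix $t$. Let $N'(n)$ count the $q=nd\in\cQ_R$ with $\psi(q)/q>t$, $d\le2e^{R^2}$, $\gcd(d,AB)=1$ and $\cX(n,d)\ne\emptyset$. Apply the Cauchy--Schwarz inequality and Lemma \ref{labels}(a), (b) to the most popular class of $d$ modulo $B$. This shows that these $q$ have
\[
\gg(\log R)^{-2}\,h(n),\qquad h(n):=\min(\varphi(n),f(n)N'(n)),
\]
distinct labels with denominator $nB$.

Now write a multiple of $n$ that we have not ignored as $q=nkd_1$, where $k$ is composed of primes dividing $2AB$ and $\gcd(d_1,2AB)=1$. By Lemma \ref{labels}(a), $q$ is counted by $N'(nk)$, or else $nk$ is even and $q$ is counted by $N'(nk/2)$. So $\varphi(n)$ times the integrand in $\Delta_R^*(n)$ is $\ll\sum_kk^{-1}(h(nk)+h(nk/2))$, where $h$ vanishes off $\N$. The sum of $1/k$ over these $k$ converges. Summing over $n$ and integrating over $t$ gives \eqref{reverse}.
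\end{proof}

\subsection*{Pairs with few ratios}
We turn to the proof of Proposition \ref{key}, beginning with the GCD estimate. It is essential that the exponent $1/10$ below does not depend on $\eta$.

\begin{lem}\label{ratio}
Let $0<\eta\le1/20$, $R\ge1/\eta$ and $\kappa=1/(20R)$. Let $V,W$ be sets of positive integers $n$ with $L(n)\le R$. Let $\cE\subseteq V\times W$ be non-empty, with $q'\le E_1$ and $r'\le E_2$ for all $(q,r)\in\cE$, and put $\cS=\{(q',r'):(q,r)\in\cE\}$. Then
\[
|\cE|\ll_\eta R^2\,(|V||W|)^{\frac12+\eta}(E_1E_2)^{\frac12-\eta}\Bigl(\frac{|\cS|}{E_1E_2}\Bigr)^{1/10}\Bigl(\frac{|V|}{E_1}\Bigr)^{\kappa}.
\]
By symmetry, the last factor may be replaced by $(|W|/E_2)^\kappa$.
\end{lem}

\begin{proof}
Put $s=\frac12+\eta$ and $\theta=\frac25-\eta-\kappa\ge\frac13$. We must show that the \emph{quality}
\[
|\cE|\Big/\bigl(|V|^{s+\kappa}|W|^s|\cS|^{1/10}E_1^\theta E_2^{\theta+\kappa}\bigr)
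\]
of the configuration $(V,W,\cE,E_1,E_2)$ is $O(R^2)$.

Fix a prime $p$. Let $\alpha_i$ and $\beta_j$ be the proportions of $V$ and $W$ with valuation $i$ and $j$. Let $\mu_{ij}$ be the proportion of $\cE$ with valuations $(i,j)$, and $z_e$ the proportion of $\cS$ with $v_p(q'/r')=e$. If $\mu_{ij}>0$, we form a new configuration: keep the elements of $V$ and $W$ with valuations $i$ and $j$, divide them by $p^i$ and $p^j$, and divide $E_1$ and $E_2$ by $p^{\max(i-j,0)}$ and $p^{\max(j-i,0)}$. If this multiplies the quality by $\tau_{ij}$, then
\begin{equation}\label{mu}
\mu_{ij}\le\tau_{ij}\,(\alpha_i\beta_j)^s\,z_{i-j}^{1/10}\,p^{-\theta|i-j|}.
\end{equation}
Since $\sum_i(\alpha_i\beta_{i-e})^{1/2}\le1$ for each $e$, summing \eqref{mu} shows that some $\tau_{ij}\gg1$.

Let $p_0$ be large in terms of $\eta$. We remove all primes $p\le p_0$ in this way, losing a factor $O_\eta(1)$ in quality. Then we remove further primes for as long as this can be done without loss. We reach a configuration in which every prime dividing an element of $V\cup W$ exceeds $p_0$ and has all $\tau_{ij}\le1$.

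For such a prime choose $k=k_p$ to maximize $\alpha_k\beta_k$, and put $t=1-\min(\alpha_k,\beta_k,z_0)$. By \eqref{mu},
\[
\sum_i\mu_{ii}\le(\alpha_k\beta_k)^\eta z_0^{1/10}\le(1-t)^\eta\le1-\eta t .
\]
If $i\ne j$, then $z_{i-j}\le t$ and one of $i,j$ differs from $k$. Also $\sum_{i\ne k}(\alpha_i\beta_{i-e})^s\le t^s$ for each $e$, and likewise with $\alpha,\beta$ exchanged. Therefore
\[
\eta t\le\sum_{i\ne j}\mu_{ij}\ll t^{s+1/10}p^{-\theta}.
\]
As $1-s-\frac1{10}=\theta+\kappa$, this gives $t\ll_\eta p^{-1+3\kappa}$. Another application of \eqref{mu} now shows that
\[
\sum_{i\ne k,\ j\ne k}\mu_{ij}\ll t^{1+2\eta}\ll_\eta p^{-1-\eta}.
\]
Put $N=\prod_pp^{k_p}$. If $p_0$ is large enough, at least half of the pairs in $\cE$ have $v_p(q)=v_p(N)$ or $v_p(r)=v_p(N)$ for every $p$. Let $M$ be the number of these pairs. For each of them $N\mid qr$, so $L(N)\le R+1$.

For such a pair write $q/N=u_1/v_1$ and $r/N=u_2/v_2$ in lowest terms. Then $v_1,v_2\mid N$ and $\gcd(u_1v_1,u_2v_2)=1$, so
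\[
q'=u_1v_2\le E_1,\qquad r'=u_2v_1\le E_2 .
\]
We bound $M$ in four ways:
\begin{equation}\label{four}
M\le|V||W|,\quad M\ll R^2E_1E_2,\quad M\ll R^3(|\cS|E_1E_2)^{1/2},\quad M\ll R^2E_1E_2\Bigl(\frac{|V|}{E_1}\Bigr)^{\frac1{2R}}.
\end{equation}
The first is trivial. For the second, each $(v_1,v_2)$ allows at most $E_1E_2/(v_1v_2)$ choices of $(u_1,u_2)$, and we use \eqref{rankin}. For the third, a given $(q',r')$ arises from at most $\tau_N(q')\tau_N(r')$ pairs, where $\tau_N(x)$ counts the common divisors of $x$ and $N$. We apply the Cauchy--Schwarz inequality and
\[
\sum_{x\le E}\tau_N(x)^2\le E\sum_{v,w\mid N}\frac1{[v,w]}\ll ER^3.
\]
The fourth follows from the second unless $T:=(E_1/|V|)^{1/2}>1$. In that case the pairs with $v_2>T$ number $\ll R^2E_1E_2T^{-1/R}$, by \eqref{rankin}. Those with $v_2\le T$ are determined by $(q,u_2,v_2)$, so they number at most $|V|E_2T=E_1E_2/T$.

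The geometric mean of the bounds \eqref{four} with weights $\frac12+\eta$, $\frac15-\eta$, $\frac15$, $\frac1{10}$ shows that the quality is $O(R^2)$.
\end{proof}

For $\psi(q)>0$ let $\rho_q$ be the power of two with $\rho_q\le\psi(q)/q<2\rho_q$, and put
\[
D(q,r):=\max(\rho_q,\rho_r)\,[q,r].
\]
The \emph{scale} of $(q,r)$ is the power of two $y$ with $y/2<D(q,r)\le y$. A \emph{box} of scale $y$ is the set of pairs of that scale with prescribed $\rho_q,\rho_r$ and with $(q',r')\in(E_1/2,E_1]\times(E_2/2,E_2]$, where $E_1,E_2\ge1$ are powers of two. For $0<\delta\le1$, a set of pairs of scale $y$ is \emph{$\delta$-sparse} if its pairs in each box with $\delta\le\rho_q/\rho_r\le1/\delta$ have $O(\delta E_1E_2)$ distinct values of $(q',r')$. In such a box, $\psi(q)$ and $\psi(r)$ vary by bounded factors, and
\begin{equation}\label{psisize}
\frac{\delta y}{2\max(E_1,E_2)}\le\psi(q),\psi(r)\le2y .
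\end{equation}

\begin{lem}\label{sparse}
Let $\cQ\subseteq\cQ_R$ satisfy $\sum_{q\in\cQ}\psi(q)\ll R^3$, and let $\cE\subseteq\cQ^2$ be a $\delta$-sparse set of scale $y$. Then for $0<\eta\le1/20$,
\[
\sum_{(q,r)\in\cE}\min(\rho_q,\rho_r)\,g\ll R^7\delta^{1/10}(1+y^{-3\eta}).
\]
\end{lem}

\begin{proof}
Let $\Psi_\rho$ be the sum of $\psi(q)$ over $q\in\cQ$ with $\rho_q=\rho$. By symmetry it is enough to treat pairs with $\rho_q=\nu\rho$ and $\rho_r=\rho$, where $\nu\le1$. Fix $\rho$ and $\nu$. In the box given by $E_1,E_2$ we have
\[
\rho_qg\ll\frac{\nu y}{E_1E_2},\qquad\psi(q)\asymp\frac{\nu y}{E_2},\qquad\psi(r)\asymp\frac y{E_1}.
\]
So $q$ and $r$ lie in sets of sizes $\alpha(E_2)E_2$ and $\beta(E_1)E_1$, where
\[
\sum_{E_2}\alpha(E_2)\ll\frac{\Psi_{\nu\rho}}{\nu y},\qquad\sum_{E_1}\beta(E_1)\ll\frac{\Psi_\rho}y.
\]
In particular all $\alpha,\beta$ are $O(C)$ with $C=1+R^3/(\nu y)$. Put $\delta'=\delta$ if $\nu\ge\delta$, and $\delta'=1$ otherwise. By Lemma \ref{ratio}, the box contributes
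\[
\ll\nu y\,R^2\,\delta'^{1/10}\,C^{3\eta}\,\bigl(\alpha(E_2)\beta(E_1)\bigr)^{1/2}\min\Bigl(\frac{E_1}{E_2},\frac{E_2}{E_1}\Bigr)^\kappa .
\]
We apply the Cauchy--Schwarz inequality for each value of $E_1/E_2$. The remaining geometric sum is $O(1/\kappa)=O(R)$. So all the boxes together contribute
\[
\ll R^3\delta'^{1/10}C^{3\eta}\nu^{1/2}(\Psi_{\nu\rho}\Psi_\rho)^{1/2}\ll R^4\delta^{1/10}\nu^{1/5}(1+y^{-3\eta})(\Psi_{\nu\rho}\Psi_\rho)^{1/2}.
\]
Now sum over $\rho$ and then over $\nu$.
\end{proof}

We shall also need the following case of \cite[Theorem 1.7]{HVW}, obtained there by taking $f=g=\varphi$, $t=1$, $C=0$ and rescaling.

\begin{lem}[Hauke-Treuer, Vazquez, Walker]\label{hvw}
Let $0<\eta\le2/5$ and $y>0$. Let $\vartheta:\N\to[0,\infty)$ be finitely supported, and put $m_q=\vartheta(q)\varphi(q)/q$. Then
\[
\sum_{\substack{q,r\\ \max(r\vartheta(q),\,q\vartheta(r))\le y\gcd(q,r)}}m_qm_r\ll_\eta y^{1-2\eta}\Bigl(\sum_qm_q\Bigr)^{1+2\eta}.
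\]
\end{lem}

\subsection*{The choice of intervals}
From now until the end of the proof of Proposition \ref{key}, assume that $\gamma\ne0$ and $\lambda(W'(\psi,\gamma))<1$. Then some set of positive measure meets no $I(a,q)$ with $\gcd(a,q)=1$ and $q$ large. Consequently:
\begin{quote}
$(*)$ There is no sequence of $1$-periodic functions $F_k$, supported on the intervals $I(a,q)$ with $\gcd(a,q)=1$ and $q\ge k$, such that $\int_0^1F_k=1$, $\int_0^1F_k^2\ll1$ and $\widehat{F_k}(j)\to0$ for each $j\ne0$.
\end{quote}
Indeed, such a sequence would converge weakly to $1$ in $L^2$.

First suppose that $\psi(q)\varphi(q)/q\ge1$ for infinitely many $q$. For such $q$, add up the indicators of the intervals of length $1/\varphi(q)$ centred at $(a+\gamma)/q$ with $\gcd(a,q)=1$. For $h\ge1$, at most $\frac{\varphi(q)^2}q\frac h{\varphi(h)}$ classes $a$ have $\gcd(a(a+h),q)=1$. Summing over $h\le q/\varphi(q)$ shows that the second moment is bounded. The $j$-th Fourier coefficient is at most $|j|/\varphi(q)$ in modulus, by the usual bound for Ramanujan sums. This contradicts $(*)$. So $\Sigma(\{q\})\le2$ for all large $q$.

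If $\gamma$ is irrational and not Liouville, fix $w\ge1$ with $|B\gamma-A|\gg B^{-w}$ for all $A\in\Z$, $B\in\N$. Otherwise let $w=1$. Put
\[
c_0=\frac1{2w+2},\qquad K=R^{1000/c_0},\qquad Z=K^{100}.
\]
Suppose, for a contradiction, that $\Sigma(\cQ_R)>R^{2\eps}$ for some $0<\eps<1$ and arbitrarily large $R$. Discard the $q$ below any fixed bound, pigeonhole among the $O(\log R)$ models with denominator at most $Z$, and then remove elements one at a time. We obtain sets $\cQ\subseteq\cQ_R$, with $R$ and $\min\cQ$ arbitrarily large, such that
\begin{equation}\label{block}
R^\eps\le\Sigma(\cQ)\le R^\eps+2,
\end{equation}
and
\begin{equation}\label{alt}
\text{all $q\in\cQ$ have the same model, or all their models have denominator $>Z$.}
\end{equation}
By Lemma \ref{labels}(d), $\sum_{q\in\cQ}\psi(q)\ll R^3$.

For $q\in\cQ$ choose a dyadic interval $J_q=[j\rho_q,(j+1)\rho_q)$ all of whose points are within $\psi(q)/q$ of $(\gamma-\gamma_q)/q$. Then $\xi(a,q)+J_q\subseteq I(a,q)$. Order $\cQ$ so that $\rho_q$ is non-increasing.

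A \emph{cell} is a triple $(A/B,\,n,\,d\bmod B)$. Its \emph{members} are the $r=ne\in\cQ$ with $\gamma_r=A/B$, $e\equiv d\pmod B$, $\gcd(e,AB)=1$ and $\cX(n,e)\ne\emptyset$. Its \emph{capacity} is $T=\lceil1/\sigma(n)\rceil$, which is $O(R)$ if the cell has a member. Let $\cD_q$ be the set of $d\mid q$, coprime to $AB$ where $A/B=\gamma_q$, such that in the cell $(\gamma_q,\,q/d,\,d\bmod B)$ fewer than $T$ members $r$ precede $q$ and have $J_r\supseteq J_q$. Define
\[
\chi_q(a):=\mathbf 1[\gcd(a,q)=1,\ d(a,q)\in\cD_q],\qquad F:=\sum_{q\in\cQ}\sum_{a\in\Z}\chi_q(a)\,\mathbf 1_{\xi(a,q)+J_q}.
\]
Let $\omega_q$ be the mean of $\chi_q$, and put $m_q=q\rho_q\omega_q$ and $m=\sum_qm_q=\int_0^1F$.

\begin{lem}\label{mass}
We have $m\gg R^\eps/\log R$. The pairs of intervals with the same model and the same label contribute $\ll m(\log R)^2$ to $\int_0^1F^2$.
\end{lem}

\begin{proof}
Fix a cell and $x\in\mathbb R$, and let $N(x)$ be the number of members $q$ with $x\in J_q$. Their intervals $J_q$ are nested, so $q/n\in\cD_q$ holds exactly for the first $\min(T,N(x))$ of them. By Lemma \ref{labels}(a),
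\[
m\gg m':=\sum_{\text{cells}}Y(n)\sigma(n)\int\min(T,N(x))\,dx .
\]
By Lemma \ref{labels}(c), the intervals with $d(a,q)>e^{R^2}$ have total length $\ll R^4e^{-R}$ modulo $1$. For the others, $|\cX(n,d)|\ll Y(n)\sigma(n)\log R$. Each $I(a,q)$ lies in the concentric $7$-fold dilate of $\xi(a,q)+J_q$, and such dilation multiplies the measure of a union of intervals by at most $7$. Hence
\[
\Sigma(\cQ)\ll1+\sum_{\text{cells}}Y(n)\int\min\bigl(1,\sigma(n)N(x)\log R\bigr)\,dx\ll1+m'\log R,
\]
and \eqref{block} gives the first claim.

Two intervals with the same model and label come from the same cell. The diagonal contributes $m$. Pairs in which one value of $d$ exceeds $e^{R^2}$ contribute $\ll R\cdot R^4e^{-R}$. By Lemma \ref{labels}(b), the rest contribute
\[
\ll(\log R)^2\sum_{\text{cells}}Y(n)\sigma(n)^2\int T\min(T,N(x))\,dx\ll m'(\log R)^2.\qedhere
\]
\end{proof}

The set $\cD_q$ is closed under taking divisors. Indeed, let $d=kd_1\in\cD_q$ and $n=q/d$. By Lemma \ref{labels}(a), every member of the cell $(\gamma_q,nk,d_1)$ is a member of $(\gamma_q,n,d)$, and the capacity of the first cell is at least that of the second.

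Split $\Z/q\Z$ into its $p$-components, and fix all components of $a$ except one. We call the set of values of this component for which $\chi_q(a)=1$ a \emph{slice}. Since $\cD_q$ is closed under divisors, a non-empty slice has the form
\begin{equation}\label{slice}
\{a:\ p\nmid a\}\qquad\text{or}\qquad\{a:\ p\nmid a,\ p^k\nmid aB+A\}\quad(1\le k\le v_p(q)).
\end{equation}
Its density is at least $\max(1-2/p,\,1/4)$.

Let $j\ne0$, and let $p^v$ be the largest prime power dividing $q$. The sum of $e^{2\pi ija/q}$ over a residue class in the $p$-component vanishes unless the size of the class divides $j$. So the sum over a slice has modulus at most $3|j|$, and
\[
\Bigl|\sum_{a\bmod q}\chi_q(a)e^{2\pi ija/q}\Bigr|\le12|j|\,p^{-v}q\omega_q.
\]
Thus $\widehat F(j)/m\to0$ as $\min\cQ\to\infty$. To contradict $(*)$ and prove Proposition \ref{key}, it now suffices to show that
\begin{equation}\label{goal}
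\int_0^1F^2\ll m^2 .
\end{equation}

\subsection*{The second moment}
For $q,r\in\cQ$ and $H\in\Z$, let $M(H)$ count the $(a,b)\in\Z^2$ with $0\le a<q$, $ar'-bq'=H$ and $\chi_q(a)=\chi_r(b)=1$. Then $M(H)\le g$. If $(q,r)$ has scale $y$, the corresponding intervals can meet only if $H$ lies in the \emph{window}
\begin{equation}\label{window}
|H-\gamma(q'-r')|\le4y,
\end{equation}
and then they contribute at most $\min(\rho_q,\rho_r)M(H)$ to $\int_0^1F^2$.

For each of the at most four choices $A_1/B_1\in\{0/1,\gamma_q\}$ and $A_2/B_2\in\{0/1,\gamma_r\}$, consider
\begin{equation}\label{Lambda}
\Lambda:=B_1B_2H+A_1B_2r'-A_2B_1q'=B_2r'(aB_1+A_1)-B_1q'(bB_2+A_2).
\end{equation}
A prime $p\mid g$ is \emph{linked} to $H$ if $p\mid\Lambda$ and $p\nmid B_1B_2$ for one of these choices. The $H$ linked to a given $p$ form at most four classes modulo $p$.

\begin{lem}\label{overlap}
Let $t\ge3$ and $P=\prod_{p\le t}p^2$. For each $(q,r)$ there is a $P$-periodic function $G\ge0$ with mean $O(1)$ such that
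\[
M(H)\le g\,\omega_q\omega_r\,G(H)\,\Xi(H),\qquad\Xi(H):=\prod_{\substack{p>t\\ p\mid q'r'\text{ or }p\text{ linked to }H}}\Bigl(1-\frac2p\Bigr)^{-2}.
\]
\end{lem}

\begin{proof}
We may assume $\omega_q\omega_r>0$. The map $(a,b)\mapsto ar'-bq'$ is a surjective homomorphism from $\Z/q\Z\times\Z/r\Z$ to $\Z/[q,r]\Z$, and $M(H)/g$ is the mean of $\chi_q(a)\chi_r(b)$ over the fibre of $H$. The uniform measure on this fibre is a product of measures $\mu_{p,H}$ on the $p$-components.

For each $p>t$ dividing $qr$ in turn, replace $\mu_{p,H}$ by the uniform measure on the whole $p$-component. With the other components fixed, the integrand is the indicator of a product $X\times X'$ of slices. We may assume that these are non-empty, with complements of densities $x,x'\le2/p$. So the replacement costs a factor at most $(1-2/p)^{-2}$.

If $p\nmid q'r'$, then $\mu_{p,H}$ has uniform marginals. If moreover $p$ is not linked to $H$, then \eqref{slice} and \eqref{Lambda} show that no point of its support has both $a\notin X$ and $b\notin X'$. In that case $\mu_{p,H}(X\times X')=1-x-x'\le(1-x)(1-x')$, and the replacement costs nothing.

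It remains to treat $p\le t$. Define $\chi_q^+\ge\chi_q$ by capping the exponents of these primes in $d(a,q)$ at $2$ before testing membership in $\cD_q$. Capping at one prime changes a slice only if $k\ge3$ in \eqref{slice}, and then increases its size by a factor $1+O(p^{-3})$. So $\chi_q^+$ has mean $O(\omega_q)$.

Let $\omega_q\omega_rG(H)$ be the integral of $\chi_q^+\chi_r^+$ against the measure obtained after the replacements. For $p\le t$, these functions depend on the $p$-component only modulo $p^2$, so $G$ has period $P$. Averaging the measures over $H$ gives the uniform measure, so $G$ has mean $O(1)$.
\end{proof}

We prove \eqref{goal} in five steps. In each step we consider only triples $(q,r,H)$ that satisfy \eqref{window} and have not been treated earlier.

\smallskip\noindent\emph{Step 1: exact coincidences.}
Call $(q,r,H)$ \emph{degenerate} if $\Lambda=0$ for a choice with $A_1A_2=0$ or with $A_1/B_1=A_2/B_2$. The equation $\Lambda=0$ says that $(a+A_1/B_1)/q=(b+A_2/B_2)/r$. If $A_2=0$, then $(a,q)$ and the choice determine the reduced fraction $b/r$, and similarly if $A_1=0$. These triples contribute $O(m)$. The other degenerate triples have the same model and the same label. They contribute $\ll m(\log R)^2\ll m^2$, by Lemma \ref{mass}.

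\smallskip\noindent\emph{Step 2: scales $y\le1/K$.}
We claim that the pairs with a non-degenerate $H$ in the window are $\delta$-sparse, with $\delta=y^{c_0}$. Take a box with $\delta\le\rho_q/\rho_r\le1/\delta$ and, say, $E_1\ge E_2$. The point $(q'-r',H)$ lies in the parallelogram
\[
\{(x,H):\ |x|\le E_1,\ |H-\gamma x|\le4y\},
\]
and it is non-zero because $H$ is non-degenerate. If the parallelogram contains at most $\delta E_1$ non-zero integer points, there are at most $\delta E_1E_2$ values of $(q',r')$, as required. This is so if its integer points are not all collinear, since by Pick's theorem their number is then at most three times the area $16yE_1$.

Otherwise the integer points are the multiples of a primitive vector $(B,A)$ with $B\ge1$, and more than $\delta E_1$ of them are non-zero. Thus
\[
B<\frac2\delta,\qquad|B\gamma-A|<\frac{8y}{\delta E_1}.
\]
For irrational non-Liouville $\gamma$ this is impossible, by the choice of $c_0$. For rational $\gamma$ it forces $A/B=\gamma$. For Liouville $\gamma$ we have $\delta=y^{1/4}$. Then $A/B$ is a convergent by Legendre's theorem, and the next convergent has denominator greater than $\delta E_1/(16y)$. By \eqref{psisize}, both $\psi(q)^{-1/2}$ and $\psi(r)^{-1/2}$ lie between $B$ and $\delta E_1/(16y)$.

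So in every possible case $\gamma_q=\gamma_r=A/B$. As $BH=A(q'-r')$, the triple is degenerate, and the claim follows. The window contains at most one integer. By Lemma \ref{sparse} with $\eta=c_0/60$, these scales contribute $\ll R^7\sum_{y\le1/K}y^{c_0/20}\ll1$.

\smallskip\noindent\emph{Step 3: many primes dividing $q'r'$.}
From now on $y>1/K$. Put $y_1=\max(y,K)$ and $t_1=(\log y_1)^5$. For every $E\ge1$,
\[
\#\Bigl\{n\le E:\sum_{p\mid n,\ p>t_1}\frac1p>1\Bigr\}\le e^{-t_1}\sum_{n\le E}\ \prod_{p\mid n,\ p>t_1}e^{t_1/p}\le e^{-t_1}E\prod_{p>t_1}\Bigl(1+\frac{2t_1}{p^2}\Bigr)\ll e^{-t_1}E .
\]
So the pairs with $\sum_{p\mid q'r',\ p>t_1}1/p>2$ are $e^{-t_1}$-sparse. The window contains $O(1+y)$ integers. By Lemma \ref{sparse}, these pairs contribute $\ll\sum_{y>1/K}y_1^2R^7e^{-t_1/10}\ll1$.

\smallskip\noindent\emph{Step 4: many large linked primes.}
Call $H$ \emph{heavy} if the primes $p>Z$ linked to it have $\sum1/p>1$. The number of heavy $H$ in the window is at most
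\[
\sum_{p\mid g,\ p>Z}\frac4p\Bigl(\frac{8y}p+1\Bigr)\ll\frac yZ+\log R .
\]
Each contributes at most $\min(\rho_q,\rho_r)g\le2\psi(q)\psi(r)/y$. So the heavy $H$ at scales $y>K$ contribute $\ll R^6(Z^{-1}+K^{-1}\log R)\ll1$.

For $1/K<y\le K$ we claim that the pairs with a heavy non-degenerate $H$ are $K^{-20}$-sparse. Lemma \ref{sparse} then bounds their total contribution by $O(R^7K^{-1}\log K)=O(1)$.

Take a box with $K^{-20}\le\rho_q/\rho_r\le K^{20}$ and, by symmetry, $E_1\ge E_2$. Only $O(1)$ pairs $(A_1/B_1,A_2/B_2)$ occur in it. The prime factors of $g$ above $e^{2R}$ have reciprocal sum less than $1/2$, and $\sum_{p\le e^{2R}}1/p\ll\log R$. By Markov's inequality it is therefore enough to prove the following, for fixed $A_i/B_i$ and a fixed prime $p>Z$ with $p\nmid B_1B_2$:
\begin{equation}\label{oneprime}
\#\{(q',r'):\ p\mid\Lambda\text{ for some non-degenerate $H$ in the window}\}\ll K^{-21}E_1E_2 .
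\end{equation}
By \eqref{model} and \eqref{psisize}, $|A_i|\ll B_i\ll K^{11}E_1^{1/2}$. Put
\[
h=B_2H-A_2(q'-r'),\qquad\Theta=KB_2+|B_2\gamma-A_2|E_1\ll K^{12}E_1,
\]
so that
\[
\Lambda=B_1h+(A_1B_2-A_2B_1)r'.
\]
By \eqref{window}, $|h-(B_2\gamma-A_2)(q'-r')|\le4KB_2$. Hence $|h|\le4\Theta$. Also, given $h$ and $r'$, the number $q'$ lies in one class modulo $B_2$ and in an interval of length $O(KB_2E_1/\Theta)$. So each $(h,r')$ allows $\ll1+KE_1/\Theta\ll K^{12}E_1/\Theta$ values of $q'$. We distinguish three cases.

\begin{itemize}
\item $\Theta\ge K^{33}$. There are $O(E_2(1+\Theta/p))$ pairs $(h,r')$ with $p\mid\Lambda$, and \eqref{oneprime} follows.
\item $\Theta<K^{33}$ and $A_2=0$. Since $\gamma\ne0$, we have $E_1\ll K^{33}$ and $|\Lambda|\ll K^{61}$. So $p\mid\Lambda$ forces $\Lambda=0$, and $H$ is degenerate.
\item $\Theta<K^{33}$ and $A_2\ne0$. Then $\gamma_r=A_2/B_2$ has denominator less than $Z$, so $\gamma_q=\gamma_r$ by \eqref{alt}. If $A_1/B_1=\gamma_q$, then $p\mid\Lambda$ forces $h=0$, and $H$ is degenerate. Otherwise $\Lambda=h-A_2r'$ is a non-zero multiple of $p$ of size $O(\Theta E_2)$. This leaves $O(\Theta E_2/p)$ values of $r'$ for each $h$. The count in \eqref{oneprime} is then $\ll K^{12}\Theta E_1E_2/p$, which is acceptable.
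\end{itemize}

\smallskip\noindent\emph{Step 5: the remaining triples.}
Fix $0<\eta_0<1/4$ with $K^{4\eta_0}\le R^{\eps/2}$, and apply Lemma \ref{overlap} with $t=\eta_0\log y_1$. Then $P\le16^t\le y_1^{3\eta_0}$.

The primes in $(t,t_1]$ contribute a bounded factor to $\Xi(H)$. By Steps 3 and 4, so do the larger primes dividing $q'r'$ and the linked primes above $Z$. Hence always $\Xi(H)\ll(\log Z)^4\ll(\log y_1)^4$. Moreover $\Xi(H)\ll1$ unless the linked primes above $t_1$ have reciprocal sum greater than $1$. Within one class modulo $P$, the number of $H$ in the window with that property is at most
\[
\sum_{p\mid g,\ p>t_1}\frac4p\Bigl(\frac{8y}{Pp}+1\Bigr)\ll\frac y{Pt_1}+\log R .
\]
The sum of $G$ over the classes modulo $P$ is $O(P)$. So the remaining $H$ satisfy
\[
\sum_HG(H)\Xi(H)\ll y+P(\log y_1)^5\ll y+y_1^{4\eta_0}\ll y+R^{\eps/2}.
\]
Since $\min(\rho_q,\rho_r)g\,\omega_q\omega_r=m_qm_r/D(q,r)$, the remaining triples contribute
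\[
\ll m^2+R^{\eps/2}\sum_{y>1/K}\frac1y\sum_{D(q,r)\le y}m_qm_r .
\]
Apply Lemma \ref{hvw} with $\vartheta(q)=qm_q/\varphi(q)$. As $\vartheta(q)\le q\rho_q$, the condition $D(q,r)\le y$ implies the condition in that lemma. The second term is therefore $\ll R^{\eps/2}K^{2\eta}m^{1+2\eta}$. By Lemma \ref{mass}, this is $O(m^2)$ if $\eta$ is small in terms of $\eps$ and $\gamma$.

This proves \eqref{goal}, and with it Proposition \ref{key} and Theorems \ref{main}--\ref{rat}.\qed

\subsection*{The extra factor is needed}
We start from the counting estimate behind the known counterexamples; see \cite[Section 3]{HMP} and \cite[Section 2]{HL}.

\begin{lem}[Hauke-Treuer, Maynard, Pollington; He, Liao]\label{hmp}
Let $A\ne0$, $B\ge1$ and $\eps>0$. There is a square-free $P_1$ coprime to $2AB$ such that at most $\eps P_1$ classes $s\bmod P_1$ admit a divisor $v$ of $P_1$ with $v\mid s$ and $\gcd(s-Av,P_1/v)=1$.
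\end{lem}

We use auxiliary primes to move the coinciding centres of those examples slightly apart. The centres become mostly distinct, while their intervals still overlap.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\gamma=A/B$ and $\eps>0$, and take $P_1$ from Lemma \ref{hmp}. Choose a square-free $P_2$, with all prime factors greater than $2|A|BP_1$, such that $S:=P_2/\varphi(P_2)\ge|A|P_1^2$. By Dirichlet's theorem there is a finite set $\mathcal L$ of arbitrarily large primes with
\[
\ell\equiv2\!\!\pmod{P_1},\qquad\ell\equiv1\!\!\pmod{P_2}\qquad(\ell\in\mathcal L),\qquad1\le\sum_{\ell\in\mathcal L}\frac1\ell\le2 .
\]
Put $\Pi=P_1P_2\prod_{\ell\in\mathcal L}\ell$. For $v\mid P_1$, $\ell\in\mathcal L$ and $q=\Pi/(v\ell)$, set $\psi(q)=qS/(B\Pi)$. This is at most $1/2$ if the primes $\ell$ are large.

The interval $I(a,q)$ has centre $b/(B\Pi)$ with $b=v\ell(aB+A)$. Let $\gcd(a,q)=1$ and put $s=b-Av$. Then
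\[
|b-s|\le S,\qquad s\equiv vaB\!\!\pmod{P_2},\qquad s\equiv Av+2vaB\!\!\pmod{P_1}.
\]
So $s$ is coprime to $P_2$ and lies in one of the classes in Lemma \ref{hmp}. There are at most $\eps B\Pi/S$ such $s$ modulo $B\Pi$. Hence the union of our intervals has measure at most $4\eps$ modulo $1$.

Counted with multiplicity, the number of centres modulo $1$ is $\sum_q\varphi(q)\asymp\Pi/S$. We count the centres shared by $(v,\ell)\ne(\tilde v,\tilde\ell)$.

If $v=\tilde v$, a shared centre has $\tilde\ell\mid aB+A$. This holds for $\varphi(q)/(\tilde\ell-1)$ of the centres of $q$, and these numbers sum to $O(\Pi/S)$.

If $v\ne\tilde v$, then $[\ell,\tilde\ell]\mid b$, and $b$ avoids the two distinct classes $Av$ and $A\tilde v$ modulo every $p\mid P_2$. There are at most $B\Pi S^{-2}/[\ell,\tilde\ell]$ such $b$. Since $P_1^2\le S$, these numbers also sum to $O(\Pi/S)$.

By the Cauchy--Schwarz inequality there are $\gg\Pi/S$ distinct centres $\xi$, each with $\lambda(U_\xi)\ge2S/(B\Pi)$. So the block contributes $\gg1$ to $\sum\lambda(U_\xi)$, uniformly in $\eps$.

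Carry this out for $\eps=2^{-k}$, $k\ge1$. At each stage take the primes $\ell$ so large that the new denominators exceed all earlier ones and at least half of the centres are new. Put $\psi=0$ elsewhere. Then $\sum\lambda(U_\xi)=\infty$, and so $\sum\varphi(n)\Delta^*(n)=\infty$ by \eqref{compare}. The Borel--Cantelli Lemma gives $\lambda(W'(\psi,\gamma))=0$.
\end{proof}

\subsection*{The example from the introduction}
The $k$-th block contributes $\asymp(\log y_k)^\beta$ to \eqref{DS}, and $L(q)\ll\log y_k=2^k$ on it. The claim for non-Liouville shifts thus follows from Theorem \ref{nonL} and the Borel--Cantelli Lemma.

For rational shifts write $y=y_k$, and choose $n=\Pi_k/b$ with probability $\varphi(n)/\Pi_k$. Each $p\le y$ then divides $b$ independently with probability $1/p$. Let $\omega(b)$ be the number of these primes. Taken alone, the $k$-th block gives $\sum_n\varphi(n)\Delta^*(n)$ the value
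\[
(\log y)^\beta\Bigl(\mathbb E\min\Bigl(1,\frac{\varphi(n)}n2^{\omega(b)}\Bigr)+O(1/y)\Bigr),\qquad\text{where}\quad\frac{\varphi(n)}n\asymp\frac b{\varphi(b)\log y}.
\]
Using $\min(1,x)\le x^s$ with $2^s=1/\log2$, we see that the expectation is $\ll(\log y)^{2^s-1-s}=(\log y)^{-\beta_0}$. It is also $\gg\mathbb P(2^{\omega(b)}\ge\log y)$, which is $(\log y)^{-\beta_0+o(1)}$ by the standard large deviation estimate for sums of independent indicators. Now $\Delta^*$ is at least its value for any one block, and at most the sum of these values. So Theorem \ref{rat} gives measure $0$ for $\beta<\beta_0$ and measure $1$ for $\beta>\beta_0$.

\section{AI declaration}
This article, including its proofs, was produced by an AI system.

\end{document}
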